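\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hr}{\mathscr{H}}
\newcommand{\Br}{\mathscr{B}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\e}{\varepsilon}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Stability of the nonlinear Dirac--Coulomb ground state]{Asymptotic stability of the ground state of the nonlinear Dirac--Coulomb equation}
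\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the small ground states of the cubic Dirac equation in the field of a point nucleus are orbitally and asymptotically stable under spherically symmetric perturbations in $H^1$. The charge is any $Z<\sqrt3/2$ outside a countable set, and no spectral hypothesis is made. Infinitely many excited states accumulate at the electronic threshold and rule out a limiting absorption principle around it. We use instead an observability estimate, obtained with the help of a dissipative operator. The Fermi golden rule is verified in an appendix by analytic continuation in $Z$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In units where $\hbar=c=m=1$, a relativistic electron attracted by a point nucleus is described by
\[
H:=-i\alpha\cdot\nabla+\beta-\frac{Z}{|x|},\qquad
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\quad
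\beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
where the $\sigma_j$ are the Pauli matrices. We take $0<Z<\sqrt3/2$, so that $H$ is self-adjoint on $H^1(\R^3;\C^4)$. Its essential spectrum is $\R\setminus(-1,1)$. Its eigenvalues start at $s:=\sqrt{1-Z^2}$ and accumulate at the electronic threshold $1$, see \cite{Thaller}. We add the self-interaction of Soler \cite{Soler}:
\begin{equation}\label{e:NLD}
i\partial_t\psi=H\psi+\mu\,(\psi^*\beta\psi)\,\beta\psi,\qquad \mu=\pm1 .
\end{equation}
This equation preserves the class of \emph{symmetric} spinors
\begin{equation}\label{e:sym}
\psi(x)=\frac1r\begin{pmatrix}v_1(r)\,\chi_0\\ -i\,v_2(r)\,(\sigma\cdot x/r)\,\chi_0\end{pmatrix},\qquad r=|x|,\quad \chi_0=\begin{pmatrix}1\\0\end{pmatrix}.
\end{equation}
A branch of symmetric standing waves $e^{-i\omega(a)t}\Psi_a$, with $\|\Psi_a\|\simeq a$ small, bifurcates from the lowest eigenvalue. We call them \emph{ground states} and ask whether they are stable.

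The energy is unbounded from below, so even orbital stability has to come from dispersion. For short range potentials, Boussaid \cite{B1,B2} constructed stable directions and stable manifolds for small standing waves. Boussaid and Cuccagna \cite{BC} proved asymptotic stability for equations without potential, under symmetry and spectral hypotheses. Cuccagna and Tarulli \cite{CT} described all small solutions for a short range trapping potential. See \cite{PS,CPS} for dimension one and \cite{BCo} for spectral stability. In \cite{BC,CT} the excited states lose their energy through the nonlinear Fermi golden rule, a mechanism which goes back to \cite{Sigal,BP,SW}; see the survey \cite{CM}. These two papers use normal forms. They require finitely many eigenvalues, non-resonance conditions and smooth data, and they assume the golden rule.

With such applications in view, Boussaid and Gol\'enia \cite{BG} proved a limiting absorption principle at both thresholds for Coulomb potentials of small charge. They point out that it cannot extend below the electronic threshold, because of the eigenvalues. The later dispersive theory also works on the continuous spectrum only; see \cite{CDS} for the massive Dirac--Coulomb operator and \cite{GJZ} for hydrogen. A nonlinear problem cannot be restricted in this way. The eigenvalues carry infinitely many internal modes, with no gap between them and the continuum, and their damping rates tend to $0$. Moreover, $\Psi_a$ is unbounded at the nucleus. We are not aware of an earlier proof of orbital stability, for all times, of a standing wave of \eqref{e:NLD}. Our main result is the following.

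\begin{theorem}\label{t:main}
Let $\mu=\pm1$. For every $Z\in(0,\sqrt3/2)$ outside a countable set, there are $\e_0,c,C>0$ with the following property. Let $0<\e<\e_0$ and let $\psi_0$ be symmetric, with $\delta:=\|\psi_0-\Psi_\e\|_{H^1}\le c\,\e$. Then the solution of \eqref{e:NLD} with $\psi(0)=\psi_0$ is global, and
\[
\psi(t)=e^{-i\theta(t)}\Psi_{a(t)}+\Upsilon(t),
\]
where $a,\theta$ are real $C^1$ functions and
\begin{enumerate}
\item $\|\Upsilon(t)\|_{H^1}+|a(t)-\e|\le C\delta$ for all $t\in\R$;
\item $\int_\R\|\la x\ra^{-2}\Upsilon(t)\|_{L^2}^4\,dt\le C\delta^2/\e^2$, and $\|\Upsilon(t)\|_{L^p}\to0$ as $|t|\to\infty$ for $2<p\le6$;
\item $a(t)$ has limits $a_\pm$ as $t\to\pm\infty$, and $\theta'(t)\to\omega(a_\pm)$.
\end{enumerate}
\end{theorem}

The space $H^1$ is scaling critical for \eqref{e:NLD}, and no decay of the data is required. The bound on $Z$ is the natural one: the self-induced potential behaves like $|x|^{2s-2}$ at the origin, and this is weaker than $|x|^{-1}$ exactly when $Z<\sqrt3/2$. The symmetry is used throughout the proof. We do not prove that $\Upsilon$ scatters to a linear solution.

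Let us describe the method. We never diagonalize the linearized operator; we decompose the solution according to its frequencies in time. Away from the eigenvalues and from their mirror images, positive commutators give bounds in $L^2_t$. Near the threshold, we show that a solution is controlled in $L^4_t$ by its values near the nucleus, because the Coulomb force brings every bound orbit back there. The golden rule then takes a simple form. The charge radiated by the quadratic terms cannot exceed the charge of the perturbation, and this bounds the local amplitude in $L^4_t$. All highly excited states have nearly the same shape near the nucleus, so a single coefficient, computed at the threshold, damps all of them together. Finally, we show that the positronic part of the solution stays small, which restores the coercivity of the energy.

Several ideas are borrowed. The modulation equations are those of Soffer and Weinstein \cite{SW1}. The use of the time spectrum, and of its extreme frequencies, is inspired by the work of Komech and Komech on global attraction \cite{KK}. Stability statements based on time integrals of local norms appear in \cite{KMM}. The exponent $3/4$ in our threshold weights is that of Fournais and Skibsted \cite{FS}, and dissipative operators were used at thresholds, in a different way, in \cite{BG}.

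In Section \ref{s:red} we reduce the problem to a perturbed linear system on the half-line. Section \ref{s:lin} contains the linear estimates and Section \ref{s:damp} the nonlinear ones. The main result is proved in Section \ref{s:main}. Appendix \ref{s:local} deals with the singularity at the origin and Appendix \ref{s:FGR} with the golden rule.

\smallskip\noindent
{\bf Notation:} We set $D_t:=i\partial_t$ and $\hat v(E):=\int e^{iEt}v(t)\,dt$. The \emph{time spectrum} $\Sp v$ is the support of $\hat v$. We write $\Hr:=L^2(\R_+;\C^2)$, $\Hr^1:=H^1_0(\R_+;\C^2)$, $\Hr_\gamma:=\la r\ra^{-\gamma}\Hr$ and $L^p\Hr:=L^p(\R_t;\Hr)$. The scalar product is antilinear on the left. Implicit constants depend only on $Z$ and on the chosen cut-off functions, unless we say otherwise.

\section{Reduction of the problem}\label{s:red}
\subsection{The radial system}
From now on $\beta=\operatorname{diag}(1,-1)$ acts in $\C^2$. For $v=(v_1,v_2)$ as in \eqref{e:sym}, equation \eqref{e:NLD} reads
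\begin{equation}\label{e:rad}
D_tv=hv+N(v),\qquad h:=\beta-\frac{Z+\sigma_1}{r}-\Jc\partial_r,\qquad N(v):=\frac{\mu}{r^2}(v^*\beta v)\beta v,
\end{equation}
where $\Jc=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The norms $\|\psi\|_{H^1}$ and $\|v\|_{\Hr^1}$ are equivalent. By Hardy's inequality, $N$ is a bounded cubic map from $\Hr^1$ to $\Hr$. The equation $(h-E)v=f$ is the system
\begin{equation}\label{e:ode}
v'=\Jc(Mv+f),\qquad M:=E-\beta+\frac{Z+\sigma_1}{r}.
\end{equation}
For real $E$, its solutions satisfy
\begin{equation}\label{e:id}
(v^*Mv)'=-r^{-2}v^*(Z+\sigma_1)v+2\Re\,(Mv)^*\Jc f .
\end{equation}
Let $\varphi(E,r)=r^s(\xi+O(r))$, with $\xi=(1,-Z/(1+s))$, be the regular solution for $f=0$.

We use the following classical facts \cite{Thaller,Weidmann,VGT}. The real operator $h$ is self-adjoint on $\Hr^1$. Its spectrum consists of $\R\setminus(-1,1)$ and of the simple eigenvalues
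\[
e_n=\big(1+Z^2/(n-1+s)^2\big)^{-1/2},\qquad n\ge1 .
\]
The function $\varphi(e_n,r)$ is $r^s\exp(-r\sqrt{1-e_n^2})$ times a polynomial of degree $n-1$; we denote by $\phi_n$ its normalized multiple. For every compact $J\subset(1,\infty)$, the spectral density is continuous and positive on $J$. Hence
\begin{equation}\label{e:fourier}
v\mapsto\int_0^\infty\varphi(E,r)^Tv(r)\,dr\quad\text{extends to a bounded map }\Hr\to L^2(J),
\end{equation}
which turns $h$ into multiplication by $E$.

Put $e_\infty:=1$ and $\phi_\infty:=\varphi(1,\cdot)$. Since $e_1=s>1/2$ and $e_2=\sqrt{(1+s)/2}$, we have
\begin{equation}\label{e:res}
\lambda_n:=2e_n-e_1\in(1,3/2),\qquad 2\le n\le\infty .
\end{equation}
For $E>1$, define the continuous functions
\[
\Gamma_n(E):=\int_0^\infty r^{-2}(\phi_1^T\beta\phi_n)\,(\varphi(E,\cdot)^T\beta\phi_n)\,dr .
\]
The \emph{Fermi golden rule} is the condition
\begin{equation}\label{e:FGR}
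\Gamma_n(\lambda_n)\ne0\quad\text{for all }n\in\{2,3,\dots\}\cup\{\infty\}.
\end{equation}

\subsection{Function spaces}
For a function $v(t,r)$, let $[v](t,r)$ and $[v]_\infty(t,r)$ be the norms of $v(\cdot,r)$ in $H^1(t-1,t+1)$ and $L^\infty(t-1,t+1)$. We measure solutions by $x_k$ and sources by $y_k$. For integers $k\ge1$,
\[
x_k(v;t):=\sup_{k<r<k+1}[v],\qquad y_k(f;t):=\|[f]\|_{L^2(k,k+1)},
\]
and, near the nucleus,
\begin{align*}
x_0(v;t)&:=\sup_{0<r<1}\big([v]+r^{-1/2}[v]_\infty\big)+\|r^{-1}[v]_\infty\|_{L^2(0,1)},\\
y_0(f;t)&:=\|[f]\|_{L^1(0,1)}+\|[f]_\infty\|_{L^2(0,1)} .
\end{align*}
The space $X^p_\gamma$ has the norm $\|\,\|\la k\ra^\gamma x_k(v;t)\|_{\ell^2_k}\|_{L^p_t}$, and $Y^p_\gamma$ is defined in the same way from $y_k$. We record four elementary properties.

(a) By the Leibniz rule, for scalar functions,
\begin{equation}\label{e:tri}
y_k(r^{-2}uvw)\lesssim\la k\ra^{-2}x_k(u)\,x_k(v)\,x_k(w).
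\end{equation}
Also $y_k\lesssim x_k$, and multiplication by a function $b(t)$ costs a factor $[b](t)$.

(b) Both $x_k(\cdot;t)$ and $y_k(\cdot;t)$ are bounded by a constant times their averages over $(t-1,t+1)$. So the spaces increase with $p$, and the local norms tend to $0$ as $|t|\to\infty$ if $p<\infty$. We have $Y^p_\gamma\subset L^p\Hr_\gamma\cap L^\infty\Hr_\gamma$ and
\begin{equation}\label{e:pair}
\iint(|v|+|\partial_tv|)(|f|+|\partial_tf|)\,dr\,dt\lesssim\|v\|_{X^p_{-\gamma}}\|f\|_{Y^{p'}_\gamma}.
\end{equation}

(c) Let $\Ac:=\R+C_c^\infty(\R;\R)$. We identify $\Pi\in\Ac$ with the operator $\Pi(D_t)$. It is a constant plus the convolution with a Schwartz function, so it is bounded on all our spaces. On functions with time spectrum in a fixed compact set, the norms of $Y^p_\gamma$ and $L^p\Hr_\gamma$ are equivalent, and $\|v\|_{X^p_0}\lesssim\|v\|_{L^p\Hr^1}$.

(d) Writing the commutator with the kernel of $\Pi$, we get
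\begin{equation}\label{e:comm}
\|[\Pi,b]v\|_{X^2_\gamma}\lesssim\|b'\|_{L^2}\|v\|_{X^\infty_\gamma}.
\end{equation}
The same argument applies to coefficients which depend smoothly on $b(t)$.

We fix $\sigma:=4/5$ and define two spaces of sources, with the usual norm on a sum:
\[
\Zc_0:=Y^2_1+\{f\in Y^2_\sigma:\ \Sp f\subset[0,2]\},\qquad \Zc:=\Zc_0+Y^1_0 .
\]
Solutions of linear equations are taken in $L^2_{\rm loc}(\R;\Hr^1)\cap H^1_{\rm loc}(\R;\Hr)$. The next two lemmata are proved in Appendix \ref{s:local}.

\begin{lemma}\label{l:local}
If $(D_t-h)v=f$, then, uniformly in $k\ge0$ and $t$,
\[
x_k(v;t)\lesssim\sum_{j=-1}^1\Big(\|[v](t+j,\cdot)\|_{L^2(k,k+1)}+y_k(f;t+j)\Big).
\]
\end{lemma}

\begin{lemma}\label{l:lwp}
For small $v(0)\in\Hr^1$, equation \eqref{e:rad} has a solution $v\in C\Hr^1\cap C^1\Hr$ on $[-10,10]$, which is small in the restriction of $X^\infty_0$ to this interval. It is the only such solution, also on any subinterval containing $0$. It depends on $v(0)$ in a Lipschitz way, in $X^\infty_0\cap L^\infty\Hr^1$.
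\end{lemma}

The solution in Theorem \ref{t:main} is the one given by this lemma. Its regularity ensures that the charge $\|v\|^2$ and the energy $\mathcal E(v):=\la v,hv\ra+\frac\mu2\int r^{-2}(v^*\beta v)^2dr$ are conserved.

\subsection{Ground states and modulation}
For small $c>0$, the operator $h-e_1$ is an isomorphism from $e^{-cr}\Hr^1\cap\phi_1^\perp$ onto $e^{-cr}\Hr\cap\phi_1^\perp$, since conjugating $h$ by $e^{cr}$ adds a bounded operator of norm $c$. The implicit function theorem gives real solutions of $hQ+N(Q)=\omega Q$ of the form
\[
Q_a=a\big(\phi_1+q(a^2)\big),\qquad q(0)=0,\qquad \omega(0)=e_1 .
\]
Here $q$, with values in $e^{-cr}\Hr^1\cap\phi_1^\perp$, and $\omega$ are smooth functions of $a^2$. The spinor associated with $Q_a$ is $\Psi_a$. We expand
\[
N(Q_a+w)=N(Q_a)+V_aw+W_a\bar w+R_a(w),
\]
where $W_a=\mu r^{-2}\beta Q_aQ_a^T\beta$, $V_a=W_a+\mu r^{-2}(Q_a^T\beta Q_a)\beta$, and $R_a$ collects the quadratic and cubic terms. The real symmetric matrices $V_a,W_a$ map $\Hr^1$ to $\Hr$, and $X^p_\gamma$ to $Y^p_{\gamma'}$ for all $\gamma,\gamma'$, with norm $O(a^2)$. Their derivatives in $a$ are $O(a)$.

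Suppose that the distance in $\Hr^1$ from $v$ to the circle $\{e^{-i\tau}Q_\e\}$ is much smaller than $\e$. By the implicit function theorem we can write
\begin{equation}\label{e:dec}
v=e^{-i\theta}(Q_a+w),\qquad \Re\la Q_a,w\ra=\Im\la\partial_aQ_a,w\ra=0,
\end{equation}
with $\|w\|_{\Hr^1}+|a-\e|$ bounded by a constant times that distance. These conditions imply
\begin{equation}\label{e:phi1}
\la\phi_1,w\ra=\la p_a,w\ra+\la q_a,\bar w\ra,
\end{equation}
where $p_a,q_a$ are $O(a^2)$ in $e^{-cr}\Hr^1$, with derivatives $O(a)$. Along a solution, $a$ and $\theta$ are $C^1$. With $\nu:=\theta'-\omega(a)$ and $Q=Q_a$, we have
\begin{equation}\label{e:w}
D_tw=(h-\theta'+V_a)w+W_a\bar w+R_a(w)-\nu Q-ia'\partial_aQ .
\end{equation}
We differentiate \eqref{e:dec} and use $(h-\omega+V_a-W_a)Q=0$ and $(h-\omega+V_a+W_a)\partial_aQ=\omega'Q$. This gives
\begin{equation}\label{e:mod}
\begin{aligned}
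a'\big(\la Q,\partial_aQ\ra-\Re\la\partial_aQ,w\ra\big)+\nu\Im\la Q,w\ra&=\Im\la Q,R_a(w)\ra,\\
\nu\big(\la Q,\partial_aQ\ra+\Re\la\partial_aQ,w\ra\big)+a'\Im\la\partial_a^2Q,w\ra&=\Re\la\partial_aQ,R_a(w)\ra .
\end{aligned}
\end{equation}
Finally, $u:=e^{-i\theta}w$ solves
\begin{equation}\label{e:u}
(D_t-h)u=V_au+W_ae^{-2i\theta}\bar u+F_2+F_m+N(u),
\end{equation}
where $F_m:=-e^{-i\theta}(\nu Q+ia'\partial_aQ)$ and
\[
F_2:=\mu r^{-2}\Big(e^{i\theta}(Q^T\beta u)\beta u+e^{-i\theta}\big((Q^T\beta\bar u)\beta u+(u^*\beta u)\beta Q\big)\Big).
\]

\section{Positive commutator estimates}\label{s:lin}
\subsection{Away from the electronic threshold}
The first estimate covers the high energies and the positronic threshold.

\begin{proposition}\label{p:reg}
Let $\Pi\in\Ac$ vanish near $\{e_n:1\le n\le\infty\}$. If $v\in X^2_0$ and $(D_t-h)v=f$, then
\[
\|\Pi v\|_{X^2_{-1}}\lesssim\|v\|_{X^\infty_0}+\|f\|_{\Zc}.
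\]
If $v(t)\perp\phi_1$ for all $t$, then $\Pi$ need not vanish near $e_1$.
\end{proposition}

\proof
Let $\chi:=r/(r+R)$ with $R\ge1$. Then $|\chi M|\lesssim\la E\ra$, uniformly in $R$. Multiplying \eqref{e:id} by $\chi$ and integrating by parts, we obtain
\begin{equation}\label{e:virial}
\int_0^\infty\frac{v^*\big(R(E-\beta)-Z-\sigma_1\big)v}{(r+R)^2}\,dr=-2\Re\int_0^\infty\chi\,(Mv)^*\Jc f\,dr
\end{equation}
for $v\in\Hr^1$ with $(h-E)v=f$. By a partition of unity, it is enough to treat three cases. We write $v_\Pi:=\Pi v$.

First, let $\supp\Pi\subset(-\infty,-1+Z^2/16]\cup[3,\infty)$, and take $R=8/Z$. On this set, $E\,(R(E-\beta)-Z-\sigma_1)\gtrsim\la E\ra^2$. Indeed, for negative $E$, the diagonal entries of $-(R(E-\beta)-Z-\sigma_1)$ are at least $R$ and $Z/2$, and the off-diagonal ones equal $1$. We apply \eqref{e:virial} to $\hat v_\Pi(E)$, multiply by $E$ and integrate. By Plancherel's theorem,
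\[
\|v_\Pi\|^2_{H^1(\R;\Hr_{-1})}\lesssim\iint(|v_\Pi|+|\partial_tv_\Pi|)\,|\partial_t\Pi f| .
\]
Since $\Pi$ vanishes on $[0,2]$, we have $\Pi f\in Y^2_1+Y^1_0$. By \eqref{e:pair}, the right-hand side is $\lesssim(\|v_\Pi\|_{X^2_{-1}}+\|v\|_{X^\infty_0})\|f\|_\Zc$. Lemma \ref{l:local} concludes.

Next, let $\Pi\in C^\infty_c((1,4))$. For all large $R$ the matrix in \eqref{e:virial} is $\gtrsim R$ on $\supp\Pi$, so that $R\iint(r+R)^{-2}|v_\Pi|^2\lesssim\iint|v_\Pi||\Pi f|$. We multiply by $R^{1-2\sigma}$ and sum over large dyadic $R$. This gives
\[
\|v_\Pi\|^2_{L^2\Hr_{-\sigma}}\lesssim\big(\|v_\Pi\|_{L^2\Hr_{-\sigma}}+\|v\|_{X^\infty_0}\big)\|f\|_\Zc,
\]
and we conclude in the same way.

Finally, if $\Pi\in C_c^\infty((-1,1))$, the resolvent of $h$, restricted to $\phi_1^\perp$ if necessary, is bounded on $\supp\Pi$. Hence $\|v_\Pi\|_{L^2\Hr^1}\lesssim\|f\|_{L^2\Hr}$. \qed

\subsection{Across the electronic threshold}
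Let $\Theta$ be the indicator function of $(0,2)$. We fix a small $\eta_0>0$, depending only on $Z$. For $E\in[1-3\eta_0,3]$ we set
\[
\kappa(r):=(|E-1|+1/r)^{1/2},\qquad R_E:=\frac{Z}{2(1-E)}\ \text{ if }E<1,\qquad R_E:=\infty\ \text{ if }E\ge1 .
\]
Let $\Phi(E,r)$ be the fundamental matrix of \eqref{e:ode} with $\Phi(E,1)=\mathrm{Id}$. Its determinant is $1$. For $r\ge1$, a solution of \eqref{e:ode} satisfies
\begin{equation}\label{e:voc}
v(r)=\Phi(r)\int_1^2\Big(\Phi(r_1)^{-1}v(r_1)+\int_{r_1}^r\Phi^{-1}\Jc f\Big)dr_1 .
\end{equation}

\begin{lemma}\label{l:wkb}
For $1\le r\le R_E$, the first row of $\Phi$ is $O(\kappa^{-1/2})$, the second is $O(\kappa^{1/2})$, and $\partial_E\Phi=O(r\kappa^{-3/2})$. If $E<1$, $R=R_E$, $v\in\Hr^1$ and $(h-E)v=f$, then
\begin{equation}\label{e:tail}
\|v\|_{L^2(R,\infty)}\lesssim R^{3/4}\Big(\|\Theta v\|+\int_1^Rr^{1/4}|f|\,dr\Big)+R^{3/2}\|f\|_{L^2(R,\infty)}.
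\end{equation}
\end{lemma}

\proof
Let $q=E-1+Z/r$ and $p=q+2$ be the diagonal entries of $M$. On $[1,R_E]$ we have $q\simeq\kappa^2$ and $p\simeq1$. Take a real solution with $f=0$, and put $\tilde v_1=(q/p)^{1/4}v_1$ and $\tilde v_2=(p/q)^{1/4}v_2$. Then
\[
\tilde v_1'=d\,\tilde v_1+\sqrt{pq}\,\tilde v_2,\qquad \tilde v_2'=-d\,\tilde v_2-\sqrt{pq}\,\tilde v_1,\qquad d:=\frac1r+\frac14\Big(\frac{q'}q-\frac{p'}p\Big).
\]
With $j:=d/\sqrt{pq}$, this gives $(|\tilde v|^2+2j\tilde v_1\tilde v_2)'=2j'\tilde v_1\tilde v_2$. Since $j=O(r^{-1/2})$ and $j'=O(r^{-3/2})$, Gronwall's lemma shows that $|\tilde v(r)|\lesssim|\tilde v(1)|$. This bounds $\Phi$, and $\Phi^{-1}$ has the same norm. The derivative is $\partial_E\Phi=\Phi\int_1^r\Phi^{-1}\Jc\Phi$.

We turn to \eqref{e:tail}. All norms are now taken on $(R,\infty)$. Put
\[
m^2:=R^{-1}\|v_1\|^2+\|v_2\|^2,\qquad b:=R^{-1/4}|v_1(R)|+R^{1/4}|v_2(R)|.
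\]
We integrate $(\Re v_1\bar v_2)'=p|v_2|^2-q|v_1|^2+O(|f||v|)$ and use $-q\ge Z/(4R)-ZR/r^2$. This gives
\[
m^2\lesssim R\|v_1/r\|^2+b^2+R^{1/2}\|f\|m .
\]
Since $\|Mv\|\lesssim m$, integrating \eqref{e:id} gives $\|v_1/r\|^2\lesssim R^{-1/2}b^2+R^{-3/2}m^2+\|f\|m$. As $\eta_0$ is small, $R$ is large, and we infer $m\lesssim R^{1/4}b+R\|f\|$. To finish, use $\|v\|\le R^{1/2}m$ and bound $b$ by \eqref{e:voc}. \qed

In particular, $|\varphi(E,r)|\lesssim\min(r^s,1)$, locally uniformly for $E\in(1,3]$. We draw two more consequences. Let $|E-1|\le3\eta_0$, $v\in\Hr^1$ and $(h-E)v=f_1+f_2$. As $\kappa^{-1/2}\le r^{1/4}$ and $\sigma>3/4$, formulas \eqref{e:voc} and \eqref{e:tail} give, for every $L$,
\begin{equation}\label{e:obs}
\|\la r\ra^{-\sigma}v\|_{L^2(0,L)}\lesssim\|\Theta v\|+\|f_1\|_{\Hr_\sigma}+C_L\|f_2\| .
\end{equation}
Here \eqref{e:tail} is needed only if $R_E<L$. Next, let $E<1$ and $(h-i\Theta-E)v=f$. Then $\|\Theta v\|^2\le\|f\|\|v\|$, and the same formulas give $\|v\|\lesssim R_E^{3/4}\|\Theta v\|+R_E^{3/2}\|f\|$. The operator $h-i\Theta-E$ is Fredholm of index $0$. Therefore
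\begin{equation}\label{e:resolv}
\|(h-i\Theta-E)^{-1}\|\lesssim(1-E)^{-3/2},\qquad 1-3\eta_0\le E<1 .
\end{equation}
The dissipative operator $h-i\Theta$ also has smoothing estimates, in the sense of Kato \cite{Kato}, on both sides of the threshold.

\begin{lemma}\label{l:damp}
Let $\Pi\in C^\infty_c((1-3\eta_0,1+3\eta_0))$. The operator
\[
T_\Pi f(t):=-i\int_{-\infty}^te^{-i(t-t')(h-i\Theta)}\,\Pi f(t')\,dt'
\]
extends to a bounded map from $L^2\Hr_\sigma+L^1\Hr$ to $L^2\Hr_{-\sigma}\cap L^\infty\Hr$. On $L^2\Hr_\sigma$, its norm is $\lesssim\sup|\Pi|$, uniformly in $\Pi$.
\end{lemma}

\proof
Let $f\in L^2\Hr_\sigma$ have compact support in time, and let $v=T_\Pi f$. Then $\Sp v\subset\supp\Pi$, $(D_t-h)v=\Pi f-i\Theta v$, and
\[
\|v\|^2_{L^\infty\Hr}+\|\Theta v\|_{L^2\Hr}^2\lesssim\int|\la v,\Pi f\ra|\,dt<\infty .
\]
Take $\zeta$ with $\zeta(0)=1$ and $\hat\zeta\in C_c^\infty$, and apply \eqref{e:obs} to the Fourier transform of $\zeta(t/T)v$. The extra source is $O(T^{-1/2})$ in $L^2\Hr$. Letting $T\to\infty$ and then $L\to\infty$, we get
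\[
\|v\|_{L^2\Hr_{-\sigma}}\lesssim\|\Theta v\|_{L^2\Hr}+\|\Pi f\|_{L^2\Hr_\sigma}.
\]
These two inequalities prove the claim on $L^2\Hr_\sigma$. By time reversal and complex conjugation, the adjoint of $T_\Pi$ obeys the same bounds. By duality, $T_\Pi$ maps $L^1\Hr$ to $L^2\Hr_{-\sigma}$. It clearly maps $L^1\Hr$ to $L^\infty\Hr$. \qed

We come to the main linear estimate.

\begin{proposition}\label{p:thr}
Let $v\in X^\infty_0$, with $\Sp v\subset[1-\eta_0,1+\eta_0]$ and $(D_t-h)v=f_1+f_2$. Then
\[
x_k(v;t)\le\la k\ra^{3/5}\rho_4(t)+\la k\ra\rho_2(t),
\]
where $\|\rho_4\|_{L^4}\lesssim\|\Theta v\|_{L^4\Hr}+\|f_1\|_{L^4\Hr_3}$ and $\|\rho_2\|_{L^2}\lesssim\|f_2\|_\Zc$. The constants depend only on $Z$.
\end{proposition}

\proof
Take $\Pi$ equal to $1$ near $[1-\eta_0,1+\eta_0]$ and supported within $2\eta_0$ of $1$. By Lemmata \ref{l:damp} and \ref{l:local}, $v^b:=T_\Pi f_2$ is bounded in $X^2_{-\sigma}$ by $C\|f_2\|_\Zc$. The function $\tilde v:=v-v^b$ solves $(D_t-h)\tilde v=f:=\Pi f_1+i\Theta v^b$. Set
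\[
g(t):=\|\Theta\tilde v(t)\|+\|f(t)\|_{\Hr_3}.
\]
Then $g$ is bounded by the sum of an $L^4$ function and an $L^2$ function, with the norms allowed for $\rho_4$ and $\rho_2$. We claim that, for large dyadic $R$,
\begin{equation}\label{e:claim}
\sup_{1\le r\le R}|\tilde v(t,r)|^2\lesssim R^{11/10}(K_R*g^2)(t),\qquad K_R\ge0,\quad\|K_R\|_{L^1}\le1 .
\end{equation}
Summing the kernels $R^{-1/10}K_R$, and using that $\Sp\tilde v$ is bounded, we get $x_k(\tilde v;t)^2\lesssim\la k\ra^{6/5}(K*g^2)(t)$ for some $K\in L^1$. For $k=0$ this follows from Lemma \ref{l:local}. Young's inequality then gives the proposition.

To prove \eqref{e:claim}, we split $\tilde v$ by a smooth dyadic partition into $O(\log R)$ pieces $v_\lambda=\Pi_\lambda\tilde v$. One piece has $|E-1|\le Z/(2R)$, and we attach to it $\lambda=1/R$. The others have $\pm(E-1)\in[\lambda/2,2\lambda]$, with $1/R\lesssim\lambda\lesssim\eta_0$. It suffices to prove \eqref{e:claim} for each piece, with $R^{21/20}$ in place of $R^{11/10}$.

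\emph{The central piece and the pieces with $E>1$.} Here $R\le R_E$, and $\kappa(r)\gtrsim\lambda^{1/2}$ for $r\le R$. By \eqref{e:voc}, $v_\lambda(t,r)$ is obtained by applying a multiplier $m(E,r)$ to $(\Theta\tilde v,f)$. Its values are linear maps from $\Hr\times\Hr_3$ to $\C^2$, and its support has length $O(\lambda)$. Put $\tau:=R\lambda^{-1/2}\gtrsim\lambda^{-1}$. Lemma \ref{l:wkb} gives $\|m\|+\tau^{-1}\|\partial_Em\|\lesssim\lambda^{-1/4}$. By Plancherel's theorem, the kernel of $m$ satisfies $\int\|\check m(t)\|^2\la t/\tau\ra^2dt\lesssim\lambda^{1/2}$. By the Cauchy--Schwarz inequality,
\[
|v_\lambda(t,r)|^2\lesssim\lambda^{1/2}\int\la t'/\tau\ra^{-2}g(t-t')^2dt',\qquad 1\le r\le R .
\]
Since $\lambda^{1/2}\tau=R$, this is the required bound.

\emph{The pieces with $E<1$.} Put $L:=1/\lambda\lesssim R$. For $r\le ZL/4$, the previous argument applies with $ZL/4$ in place of $R$. For larger $r$, let
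\[
\tau:=L^{3/2+1/20},\qquad \mathcal M(t)^2:=\int\la t'/\tau\ra^{-2}g(t-t')^2dt' .
\]
The function $v_\lambda$ is obtained by applying the multiplier $\Pi_\lambda(E)(E-h+i\Theta)^{-1}$ to $f+i\Theta\tilde v$. By \eqref{e:resolv}, its kernel has norm $O(L^{3/2}(L^{3/2}/|t|)^l)$ for every $l$. So the part of the source at distance more than $\tau$ from $t$ contributes $O(\mathcal M(t))$ to $\|v_\lambda(t)\|$. So does the remaining part, by Lemma \ref{l:damp}. The same argument applies to $(E-1)\Pi_\lambda/\lambda$. Thus
\[
\|v_\lambda(t)\|+L\|(D_t-1)v_\lambda(t)\|\lesssim\mathcal M(t).
\]
Also $\|\Pi_\lambda f(t)\|_{\Hr_3}\lesssim\mathcal M(t)$. In the norm of $L^2(ZL/4,\infty)$, the equation now gives
\[
\|\partial_rv_{\lambda,2}\|+\|\partial_rv_{\lambda,1}-2v_{\lambda,2}\|\lesssim\mathcal M/L .
\]
On each interval of length $L^{1/2}$ in this half-line, $v_\lambda(t)$ therefore differs from an affine function by $O(L^{-1/4}\mathcal M)$, uniformly. Together with $\|v_\lambda\|\lesssim\mathcal M$, this yields $|v_\lambda(t,r)|^2\lesssim L^{-1/2}\mathcal M(t)^2$. As $L^{-1/2}\tau=L^{21/20}$, the proof is complete. \qed

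\section{Radiation damping}\label{s:damp}
In this section we assume \eqref{e:FGR}. We consider a solution which has the form \eqref{e:dec} on $[-T,T]$, with
\begin{equation}\label{e:boot}
\|u(t)\|_{\Hr^1}+|a(t)-\e|\le B,\qquad \vartheta:=\e^2+B/\e\ \text{ small}.
\end{equation}
We will use finitely many cut-off functions in frequency. They depend only on $Z$, and $\vartheta$ is chosen small after them. No constant depends on $T$, $\e$ or $B$.

We apply Lemma \ref{l:lwp} at each time $t_0$, and compare $v$ with the standing wave through $e^{-i\theta(t_0)}Q_{a(t_0)}$. This extends $v$ and \eqref{e:dec} to $|t|\le T+5$, with $\|u\|_{\Hr^1}\lesssim B$. By \eqref{e:mod}, $|a'|+\e|\nu|\lesssim\e B^2$, so $e^{-i\theta}Q_a$ stays within $O(\e B^2)$ of that standing wave over bounded times. Hence $\|x_k(u;t)\|_{\ell^2}\lesssim B$ for $|t|\le T+4$. Now \eqref{e:mod} and \eqref{e:tri} give
\begin{equation}\label{e:modest}
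[a'](t)+\e[\nu](t)\lesssim\e\,\ell(t)^2,\qquad \ell(t):=\|\la k\ra^{-2}x_k(u;t)\|_{\ell^2}.
\end{equation}
Let $\zeta$ be a smooth cut-off, equal to $1$ on $[-T,T]$ and supported in $|t|<T+1$, with derivatives bounded independently of $T$. We leave $a$ and $\theta$ unchanged on $|t|\le T+1$, and extend them to $\R$ by cutting off $a'$ and $\nu$ before $|t|=T+2$. Put
\[
U:=\zeta u,\qquad U^c:=e^{-2i\theta}\bar U .
\]
Both are $O(B)$ in $X^\infty_0$. By \eqref{e:u},
\begin{equation}\label{e:U}
(D_t-h)U=G:=G_0+i\zeta'u,\qquad G_0:=V_aU+W_aU^c+\zeta\big(F_2+F_m+N(u)\big).
\end{equation}
Our aim is to bound the finite quantities
\[
A:=\|U\|_{X^4_{-2}},\qquad \Lambda:=B+\e A^2+\|\zeta N(u)\|_{\Zc_0}.
\]
From \eqref{e:tri} and \eqref{e:modest} we read off
\begin{gather}
\|[a']\|_{L^2}+\e\|[\nu]\|_{L^2}+\|\zeta(F_2+F_m)\|_{Y^2_1}+\|\zeta'u\|_{Y^1_0}\lesssim\Lambda,\label{e:b1}\\
\|G_0-\zeta N(u)\|_{Y^4_5}+\|G\|_{L^4\Hr}\lesssim\e^2A+B,\qquad \|G_0\|_{L^\infty\Hr}\lesssim\e^2B.\label{e:b2}
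\end{gather}

\subsection{Square integrable frequencies}
We first show that the phase is almost monochromatic.

\begin{lemma}\label{l:phase}
Let $\varrho>0$. For small $\vartheta$, there is a function $b$ with $\Sp b\subset[e_1-\varrho,e_1+\varrho]$ and
\[
\|e^{-i\theta}-b\|_{W^{1,\infty}}\lesssim\e^2,\qquad\|e^{-i\theta}-b\|_{H^1(\R)}\lesssim\Lambda/\e .
\]
\end{lemma}

\proof
Let $b:=\Pi e^{-i\theta}$, where $\Pi$ is supported in the given interval and equals $1$ near $e_1$. The difference $d:=e^{-i\theta}-b$ satisfies
\[
(D_t-e_1)d=(1-\Pi)\big((\theta'-e_1)e^{-i\theta}\big)=(\omega(a)-e_1)d-[\Pi,\omega(a)]e^{-i\theta}+(1-\Pi)(\nu e^{-i\theta}).
\]
The multiplier $(1-\Pi(E))/(E-e_1)$ has an integrable kernel, and $\theta'-e_1=O(\e^2)$. So the first expression gives the first bound. Since $\theta'$ is constant near $\pm\infty$, we have $d\in L^2$. The second expression and \eqref{e:b1} give $\|d\|_{H^1}\lesssim\e^2\|d\|_{L^2}+\Lambda/\e$. \qed

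Thus replacing $e^{-i\theta}$ by $b$, in front of a function which is $O(B)$ in $X^\infty_0$, costs $O(\vartheta\Lambda)$ in $X^2_0$. Let $I:=[e_2,1]$ and $S:=I\cup(2e_1-I)$. The mirror image $2e_1-I$ lies in $(0,e_1)$.

\begin{lemma}\label{l:L2}
Let $\Pi\in\Ac$ vanish near $S$. For small $\vartheta$,
\[
\|\Pi U\|_{X^2_{-1}}+\|\Pi U^c\|_{X^2_{-1}}\lesssim\Lambda,\qquad\|\Pi(V_aU+W_aU^c)\|_{Y^2_1}\lesssim\vartheta\Lambda .
\]
\end{lemma}

\proof
Choose $\varrho<(e_2-e_1)/20$ such that $\Pi=0$ on $\{\dist(E,S)\le6\varrho\}$. By \eqref{e:comm} and \eqref{e:b1}, commuting a multiplier with $V_a$, $W_a$, $p_a$, $q_a$ or $\omega(a)$ costs $O(\e B\Lambda)$. So the second bound follows from the first.

\emph{Step 1: the edges of $I$.} Let $\Pi_e$ equal $1$ for $\varrho\le\dist(E,I)\le6\varrho$ and be supported where $\varrho/2<\dist(E,I)<7\varrho$. Conjugating \eqref{e:U}, we find
\[
(D_t+h-2e_1)U^c=2(\omega(a)-e_1)U^c-V_aU^c-W_aU+f,\qquad\|f\|_{L^2\Hr}\lesssim\Lambda,
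\]
where $f$ includes the term $2\nu U^c$. On $\supp\Pi_e$, the number $2e_1-E$ lies in $(-1,e_1)$, hence in the resolvent set of $h$. Therefore
\[
\|\Pi_eU^c\|_{L^2\Hr^1}\lesssim\e^2\|\Pi_eU^c\|_{L^2\Hr^1}+\e^2\|\Pi_eU\|_{X^2_{-1}}+\Lambda .
\]
Proposition \ref{p:reg}, applied to $\Pi_eU$ with a slightly larger multiplier, gives
\[
\|\Pi_eU\|_{X^2_{-1}}\lesssim\e^2\|\Pi_eU\|_{X^2_{-1}}+\e^2\|\Pi_eU^c\|_{X^2_{-1}}+\Lambda .
\]
All these norms are finite. By property (c), $\Pi_eU$ and $\Pi_eU^c$ are $O(\Lambda)$ in $X^2_{-1}$.

\emph{Step 2: the other frequencies.} Write $d=\dist(E,S)$. Let $\Pi_o\in\Ac$ equal $0$ for $d\le4\varrho$ and $1$ for $d\ge5\varrho$. Let $\Pi_o'\in\Ac$ equal $0$ for $d\le2\varrho$ and $1$ for $d\ge3\varrho$. We apply Proposition \ref{p:reg} to the part of $\Pi_oU$ orthogonal to $\phi_1$. For the remaining part we use $\la\phi_1,U\ra=\la p_a,U\ra+\la q_a,U^c\ra$, which follows from \eqref{e:phi1}. With all norms in $X^2_{-1}$, we obtain
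\[
\|\Pi_oU\|\lesssim\e^2\|\Pi_oU\|+\e^2\|\Pi_oU^c\|+\Lambda .
\]
Take $b$ from Lemma \ref{l:phase}, with $\varrho/2$ in place of $\varrho$. The map $v\mapsto b^2\bar v$ sends the frequency $E$ to within $\varrho$ of $2e_1-E$, and this reflection preserves $d$. Hence
\[
\Pi_oU^c=\Pi_o\big(b^2\,\overline{\Pi_o'U}\big)+O(\Lambda).
\]
Write $\Pi_o'-\Pi_o=\Pi'+\Pi''$, with $\Pi'$ supported near $I$ and $\Pi''$ near $2e_1-I$. Then $\Pi'U=\Pi'\Pi_eU$. Since $U=e^{-2i\theta}\overline{U^c}$, we also have $\Pi''U=\Pi''(b^2\overline{\Pi_eU^c})+O(\Lambda)$. By Step 1, $\|\Pi_oU^c\|\lesssim\|\Pi_oU\|+\Lambda$. The estimate closes, and $\Pi=\Pi\Pi_o$. \qed

\subsection{The excited states}
Fix a compact interval $J\subset(1,2)$ whose interior contains $[\lambda_2,\lambda_\infty]$. Let $\eta_1\le\eta_0/2$ be a small number, to be fixed in the proof of Proposition \ref{p:FGR} in terms of $Z$ only. Choose $n_0\ge2$ with $e_{n_0+1}>1-\eta_1$. Then choose $\eta<\eta_1/10$ such that
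\[
20\eta<e_{n+1}-e_n\quad(1\le n\le n_0),\qquad \Gamma_n(E)\neq0\quad(|E-\lambda_n|\le5\eta,\ 2\le n\le n_0).
\]
In this subsection, $C_0$ denotes constants which depend only on $Z$, and not on $\eta_1,n_0,\eta$.

For $2\le n\le n_0$, let $\Pi_n$ equal $1$ within $\eta$ of $e_n$ and be supported within $2\eta$ of it. Define $\Pi_\infty$ in the same way from the interval $[e_{n_0+1},1]$. Set
\[
z_n:=\la\phi_n,\Pi_nU\ra,\qquad U_\infty:=\Pi_\infty U,\qquad z:=\sum_{n=2}^{n_0}z_n\phi_n+U_\infty .
\]
We can write $1-\Pi_\infty-\sum\Pi_n=\Pi_o+\Pi_g$, where $\Pi_o\in\Ac$ vanishes near $S$ and $\Pi_g$ has compact support in the resolvent set of $h$. Then $U=z+\Pi_oU+U_g$. Here $U_g=m(D_t)G$, where $m$ is built from the resolvent and the reduced resolvents of $h$, and is smooth and compactly supported with values in $\mathcal B(\Hr,\Hr^1)$. By \eqref{e:b2}, $\|U_g\|_{X^4_0}\lesssim\e^2A+B$. We interpolate Lemma \ref{l:L2} with the bound in $X^\infty_0$ and obtain
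\begin{equation}\label{e:r}
\|U-z\|_{X^4_{-2}}\lesssim\rf:=\e^2A+(B\Lambda)^{1/2},\qquad\text{where}\quad\e A\rf+\e\rf^2\lesssim\vartheta\Lambda .
\end{equation}
We apply Proposition \ref{p:thr} to $U_\infty$, with $f_1=\Pi_\infty(G_0-\zeta N(u))$. This gives
\begin{equation}\label{e:Uinf}
\begin{gathered}
x_k(U_\infty)\le\la k\ra^{3/5}\rho_4+\la k\ra\rho_2,\\
\|\rho_4\|_{L^4}\le C_0\|\Theta U_\infty\|_{L^4\Hr}+C(\e^2A+B),\qquad\|\rho_2\|_{L^2}\lesssim\Lambda .
\end{gathered}
\end{equation}
Since $U_\infty$ is also $O(B)$ in $X^\infty_0$, it follows that
\begin{equation}\label{e:Ainf}
A_\infty:=\|U_\infty\|_{X^4_{-2}}\le C_0\|\Theta U_\infty\|_{L^4\Hr}+C\rf .
\end{equation}
Take $b$ from Lemma \ref{l:phase} with $\varrho=\eta$. The leading part of the source is $\Qc:=\mu\e(\Qc_1+\Qc_2)$, with
\[
\Qc_1:=r^{-2}\bar b\,(\phi_1^T\beta z)\beta z,\qquad\Qc_2:=r^{-2}b\,\big((\phi_1^T\beta\bar z)\beta z+(z^*\beta z)\beta\phi_1\big).
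\]
As $\Sp z\subset[e_2-2\eta,1+2\eta]$, we have $\Sp\Qc_1\subset[0,2]$ and $\Sp\Qc_2\subset(0,1)$.

\begin{lemma}\label{l:source}
We have $\|\zeta N(u)\|_{\Zc_0}\lesssim\vartheta\Lambda$. If $\Pi\in\Ac$ vanishes near $S$, then
\[
\Pi G_0=\Pi\Qc+p(t)\phi_1+G_1,\qquad\|G_1\|_{\Zc_0}\lesssim\vartheta\Lambda,
\]
for some scalar function $p$. If $\Pi$ also vanishes on $[0,2]$, then $\|G_1\|_{Y^2_1}\lesssim\vartheta\Lambda$.
\end{lemma}

\proof
Put $b_k:=x_k(U)+x_k(U_\infty)$ and $d_k:=x_k(U-U_\infty)\le b_k$. At each time, $\|b_k\|_{\ell^2}\lesssim B$. The function $U-U_\infty-\Pi_oU$ is $O(A+B)$ in $X^4_0$. After enlarging the majorants in \eqref{e:Uinf}, we therefore have
\[
b_k\le\la k\ra^{3/5}\rho_4+\la k\ra\rho_2,\qquad d_k\le\rho_4+\la k\ra\rho_2,
\]
with $\|\rho_4\|_{L^4}\lesssim A+B$ and $\|\rho_2\|_{L^2}\lesssim\Lambda$. Distinguishing which term dominates in each bound, we get
\[
b_k^2\lesssim\la k\ra^{6/5}\rho_4^2+B\la k\ra\rho_2,\qquad b_kd_k\lesssim\la k\ra^{3/5}\rho_4^2+B\la k\ra\rho_2 .
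\]
Since $\sigma-2=-6/5$, inequality \eqref{e:tri} yields
\[
\la k\ra^\sigma y_k(N(U_\infty))+\la k\ra\, y_k(N(U)-N(U_\infty))\lesssim b_k(\rho_4^2+B\rho_2).
\]
So $N(U_\infty)$ in $Y^2_\sigma$, and $N(U)-N(U_\infty)$ in $Y^2_1$, have norms $\lesssim B(A+B)^2+B^2\Lambda\lesssim\vartheta\Lambda$. Moreover $\Sp N(U_\infty)\subset[0,2]$, and $\zeta N(u)-N(U)$ is $O(B^3)$ in $Y^2_1$. This proves the first claim.

All the other errors are $O(\vartheta\Lambda)$ in $Y^2_1$. For the linear terms this is Lemma \ref{l:L2}. In $F_m$ we replace $Q$ by $a\phi_1$ and $\partial_aQ$ by $\phi_1$, which costs $O(\e^2\Lambda)$ by \eqref{e:b1}. In $\zeta F_2$ we first replace $u$ by $U$ and drop $\zeta$, which costs $O(\e B^2)$. We then replace $U$ by $z$, using \eqref{e:r}. Finally we replace $Q$ by $\e\phi_1$ and $e^{-i\theta}$ by $b$, which costs $O(\vartheta\e A^2)$. \qed

\begin{proposition}\label{p:FGR}
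For small $\vartheta$, we have $\Lambda\lesssim B$.
\end{proposition}

\proof
For a source $f$, define its radiating part
\[
\Sc f(E):=\int_0^\infty\varphi(E,r)^T\hat f(E,r)\,dr,\qquad E\in J,
\]
as a limit in $L^2(J)$ of integrals over $(0,L)$. It is bounded from $\Zc$ to $L^2(J)$. On $Y^2_\sigma$ this follows from the boundedness of $\varphi$, and on $Y^1_0$ from \eqref{e:fourier}. Since $U$ has compact support in time, \eqref{e:U} gives $\Sc G=0$. Moreover $\Sc(p\phi_1)=0$ and $\Sc\Qc_2=0$. We apply Lemma \ref{l:source} with $\Pi=1$ on $J$, and recall that $\|\zeta'u\|_{Y^1_0}\lesssim B$. We obtain
\begin{equation}\label{e:shell}
\|\Tc(z,z)\|_{L^2(J)}\lesssim\Rc:=\frac{B+\vartheta\Lambda}{\e},\qquad\Tc(v,w):=\Sc\big(r^{-2}\bar b\,(\phi_1^T\beta v)\beta w\big).
\end{equation}
Let $|v|_*:=\sup_r\la r\ra^{-3}\|v(\cdot,r)\|_{L^4}\le C_0\|v\|_{X^4_{-2}}$. Since $1/2\le|b|\le2$, $2s>1$ and $\phi_1$ decays exponentially,
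\begin{equation}\label{e:bil}
\|\Tc(v,w)\|_{L^2(J)}\le C_0|v|_*|w|_* .
\end{equation}

\emph{The first eigenvalues.} Put $A_n:=\|z_n\|_{L^4}$ for $2\le n\le n_0$, and look at the window $|E-\lambda_n|\le5\eta$. It contains $\Sp(\bar bz_n^2)$, and
\[
\Tc(z_n\phi_n,z_n\phi_n)=\Gamma_n(E)\,\widehat{\bar bz_n^2}(E).
\]
The norm of this term is $\gtrsim A_n^2$. Every other product of two components of $z$ with indices at least $n$ has its spectrum above the window. The remaining products contain a factor $z_l$ with $l<n$. Hence
\begin{equation}\label{e:An}
A_n^2\lesssim\Rc+A\sum_{2\le l<n}A_l .
\end{equation}

\emph{The threshold.} Write $U_\infty=c(t)\phi_\infty+d$, with $\la\Theta\phi_\infty,d(t)\ra=0$. Then $\Sp c\subset\Sp U_\infty\subset[1-2\eta_1,1+2\eta_1]$ and
\[
(h-1)d=(D_t-1)U_\infty-\Pi_\infty G=:f .
\]
By Bernstein's inequality and \eqref{e:b2}, $\|f\|_{L^4\Hr_{-2}}\le C_0\eta_1A_\infty+C\rf$. On $(0,2)$, variation of constants (see Appendix \ref{s:local}) shows that $d$ is a multiple of $\phi_\infty$ plus $O(\|\Theta f\|)$, uniformly in $r$. The orthogonality condition controls the multiple. For larger $r$ we use \eqref{e:voc} at $E=1$. This gives $|d(t,r)|\le C_0\la r\ra^3\|f(t)\|_{\Hr_{-2}}$, so that $|d|_*\le C_0\eta_1A_\infty+C\rf$. For small $\eta_1$, we deduce from \eqref{e:Ainf} that
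\[
A_\infty\le C_0\|c\|_{L^4}+C\rf,\qquad|d|_*\le C_0\eta_1\|c\|_{L^4}+C\rf .
\]
The spectrum of $\bar bc^2$ lies within $5\eta_1$ of $\lambda_\infty$. For small $\eta_1$, we have $|\Gamma_\infty(E)|\ge|\Gamma_\infty(\lambda_\infty)|/2$ there. By \eqref{e:bil},
\[
\|\Tc(U_\infty,U_\infty)\|_{L^2(J)}\ge C_0^{-1}\|c\|_{L^4}^2-C_0\big(\|c\|_{L^4}+|d|_*\big)|d|_* .
\]
We now fix $\eta_1$ so small that the right-hand side is at least $\|c\|^2_{L^4}/(2C_0)-C\rf^2$. By \eqref{e:r}, $\rf^2\lesssim\Rc$. Thus \eqref{e:shell} gives
\[
A_\infty^2\lesssim\Rc+A\sum_{l=2}^{n_0}A_l .
\]

By this inequality and induction in \eqref{e:An}, for each $\iota>0$ there is $C_\iota$ such that $A_\infty+\sum_nA_n\le\iota A+C_\iota\Rc^{1/2}$. On the other hand, $A\lesssim A_\infty+\sum_nA_n+\rf$ by \eqref{e:r}. Choosing $\iota$ small, we get $\e A^2\lesssim B+\vartheta\Lambda$. With Lemma \ref{l:source}, this yields $\Lambda\lesssim B+\vartheta\Lambda$. \qed

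\section{Main result}\label{s:main}
Theorem \ref{t:main} follows from the next statement and Proposition \ref{p:generic}.

\begin{theorem}\label{t:true}
Let $0<Z<\sqrt3/2$ satisfy \eqref{e:FGR}. Then the conclusions of Theorem \ref{t:main} hold.
\end{theorem}

\subsection{Orbital stability and local decay}
At time $0$ we have \eqref{e:dec}, with $\|u(0)\|_{\Hr^1}+|a(0)-\e|\lesssim\delta$. We assume \eqref{e:boot} on $[-T,T]$, with $B\ge\delta$, and we improve it.

By \eqref{e:dec}, the charge equals $\|Q_a\|^2+\|u\|^2$. Its conservation gives $|a(t)-a(0)|\lesssim B^2/\e$. Next, let $\omega_0:=\omega(a(0))$ and expand the conserved quantity $\mathcal E(v)-\omega_0\|v\|^2$ around $Q_a$. The linear term vanishes by \eqref{e:dec}. The term of order zero has derivative $(\omega(a)-\omega_0)\,\partial_a\|Q_a\|^2$ in $a$, so it varies by $O(B^4)$. Hence
\[
\la u(t),(h-e_1)u(t)\ra\le C(\delta^2+\e^2B^2).
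\]
Let $m\in\Ac$ equal $0$ on $[-1/2,4]$ and $1$ outside $(-1,5)$. On the spectrum of $h$, with $e_1$ removed, we have $E^2\le C(E-e_1)+C'E^2m(E)^2$. Also $|\la\phi_1,u\ra|\lesssim\e^2B$ by \eqref{e:phi1}. Therefore
\begin{equation}\label{e:coer}
\|u(t)\|_{\Hr^1}\lesssim\delta+\e B+\|h\,m(h)u(t)\| .
\end{equation}

The last term contains the positronic part of $u$, which we estimate by duality. Let $g$ be a unit vector in the domain of $h$, and put $V(t'):=e^{-i(t'-t)h}m(h)h^{-1}g$. Let $\Pi\in\Ac$ equal $0$ on $[-1/4,3]$ and $1$ outside $(-1/3,7/2)$, so that $\Pi V=V$. By Lemma \ref{l:local}, $\|V\|_{X^\infty_0}\lesssim1$. We apply Proposition \ref{p:reg} to $V$ multiplied by cut-offs in time which tend to $1$, and get $\|V\|_{X^2_{-1}}\lesssim1$. For $|t|\le T$, Duhamel's formula gives
\[
\la g,h\,m(h)u(t)\ra=\la hV(0),hu(0)\ra-i\int_0^t\la h^2V,\Pi G_0+(1-\Pi)G_0\ra\,dt' .
\]
The first term is $O(\delta)$. Since $\Pi\Qc=0$ and $V\perp\phi_1$, Lemma \ref{l:source} allows us to replace $\Pi G_0$ by $G_1$, where $\|G_1\|_{Y^2_1}\lesssim\vartheta\Lambda\lesssim\vartheta B$ by Proposition \ref{p:FGR}. We write $h^2V=D_t^2V$, integrate by parts once and use \eqref{e:pair}. The contribution of $\Pi G_0$ is thus $O(\vartheta B)$. For the other part, the function
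\[
k(E):=(1-\Pi(E))\,h\,m(h)(E-h)^{-1}
\]
is smooth and compactly supported, with values in $\mathcal B(\Hr)$. We have $h\,m(h)(1-\Pi)G_0=(D_t-h)k(D_t)G_0$. The corresponding integral reduces to boundary terms, which are $O(\|G_0\|_{L^\infty\Hr})=O(\e^2B)$. With \eqref{e:coer}, we conclude that
\[
\|u(t)\|_{\Hr^1}+|a(t)-\e|\le C_1\big(\delta+(\e+\vartheta)B\big),\qquad|t|\le T,
\]
where $C_1$ depends only on $Z$.

We take $B=K\delta$ with $K$ large, and then $\e_0$ and $c$ small. The last bound improves \eqref{e:boot} by a factor $2$. By continuity and Lemma \ref{l:lwp}, the solution is global and satisfies \eqref{e:boot} on $\R$. This is assertion (1).

We let $T\to\infty$ in Proposition \ref{p:FGR} and get $\e\|u\|^2_{X^4_{-2}}\lesssim\delta$. This is the integral bound in (2). By property (b), $\ell(t)\to0$ as $|t|\to\infty$. Recall that $\|\Upsilon\|_{L^p}^p\simeq\int|u|^pr^{2-p}dr$. For $2<p\le6$, the integral over $r<L$ is at most $C_L\ell(t)^p$, and the integral over $r>L$ is $O(\delta^pL^{2-p})$. This proves (2). By \eqref{e:modest}, we also have $\nu(t)\to0$.

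\subsection{Convergence of the amplitude}
By conservation of the charge, it remains to show that $\|w(t)\|^2$ has limits as $t\to\pm\infty$. Constants may now depend on $\e$. By Fatou's lemma, $a'$ and $\nu$ are in $L^2$, $N(u)\in L^2\Hr$, and Lemmata \ref{l:phase} and \ref{l:L2} hold for the true phase $\theta$ and for $u$ in place of $U$.

Let $\Sigma_\pm:=\pm[e_2-e_1-\varrho,\,1-e_1+\varrho]$ and $\Sigma:=\Sigma_+\cup\Sigma_-$. By \eqref{e:res}, $2(e_2-e_1)>1-e_1$. So we can fix $\varrho$ such that the $3\varrho$-neighborhood $\Sigma'$ of $\Sigma$ satisfies $0\notin\Sigma'+\Sigma'+\Sigma'$, and such that the $4\varrho$-neighborhood of $e_1+\Sigma_-$ lies in $(0,e_1)$. Take $b$ from Lemma \ref{l:phase} with $\varrho/2$. Take $\Pi_o$ vanishing near $S$ and equal to $1$ outside its $\varrho/2$-neighborhood. Then
\[
w=w^\flat+w^\sharp,\qquad w^\flat:=\bar b\,(1-\Pi_o)u\in X^\infty_0\cap X^4_{-2},\qquad\Sp w^\flat\subset\Sigma,\qquad w^\sharp\in X^\infty_0\cap X^2_{-1}.
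\]
Let $\Br$ be the Banach space of continuous functions of $r$ with norm
\[
\|v/r\|_{L^2(0,1)}+\sup_{r<1}r^{-1/2}|v|+\sup_{r\ge1}r^{-2}|v| .
\]
Then $\|w(t)\|_\Br\lesssim\ell(t)$. By \eqref{e:w} and \eqref{e:mod},
\begin{equation}\label{e:w2}
D_tw=(h-\theta'+V_a)w+W_a\bar w+\mathsf q_a(w)+N(w)+O(\ell^3).
\end{equation}
Here $\mathsf q_a:\Br\to\Hr_5$ is a bounded quadratic map in $(w,\bar w)$, which depends smoothly on $a$, and the remainder is measured in $\Hr_5$.

We write $f\sim g$ if $\int_0^t(f-g)$ converges as $t\to\pm\infty$. We use the following remark. Suppose that $P\in L^2(\R)$ takes its values in a Banach space and has no spectrum near $0$. Let $l_a$ be a smooth family of bounded linear forms. Then $l_{a(t)}(P(t))\sim0$. Indeed, $P=\tilde P'$ with $\tilde P\in H^1(\R)$, and we integrate by parts, using $a'\in L^2$. We will apply this to products of $\Br$-valued functions, seen in projective tensor powers of $\Br$.

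Since $\Im\la w,N(w)\ra=0$, we have
\[
\tfrac12\partial_t\|w\|^2=\Im\la w,W_a\bar w\ra+\Im\la w,\mathsf q_a(w)\ra+O(\ell^4).
\]
In the cubic term, replacing $w$ by $w^\flat$ produces an integrable error. The remark then applies, as $0\notin\Sigma+\Sigma+\Sigma$.

For the quadratic term, let $\Pi_-$ equal $1$ within $\varrho$ of $\Sigma_-$ and be supported within $2\varrho$ of it. Let $\Pi_+(E):=\Pi_-(-E)$, $w_\pm:=\Pi_\pm w$ and $w_0:=w-w_+-w_-$. Then $w_0\in L^2\Br$ has no spectrum near $\Sigma$, and $w_\pm=\Pi_\pm w^\flat+\Pi_\pm w^\sharp$. The remark applies to the products $w_+w_+$, $w_-w_-$ and $(\Pi_\pm w^\flat)w_0$. The products $w_0w_0$ and $(\Pi_\pm w^\sharp)w_0$ are integrable. Thus
\begin{equation}\label{e:last}
\partial_t\|w\|^2\sim4\Im\la w_-,W_a\bar w_+\ra .
\end{equation}

To treat this resonant term, we first note that
\begin{equation}\label{e:wminus}
w_-\in L^4\Hr_5+L^2\Hr .
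\end{equation}
Indeed, modulo $L^2\Hr$, we have $w_-=\Pi_-(\bar b\,\Pi'u)$ for some $\Pi'\in C_c^\infty((0,e_1))$. The source in \eqref{e:u} lies in $L^4\Hr_5+L^2\Hr$, and the resolvent of $h$ preserves $\Hr_5$, because $[h,\la r\ra]$ is bounded. Since $\Sp w_-$ is compact, \eqref{e:wminus} also gives $\|w_-(t)\|\to0$. Now we apply $\Pi_-$ to \eqref{e:w2}:
\[
D_tw_-=(h-\omega(a)+V_a)w_-+W_a\bar w_++f,
\]
where
\[
f=[\Pi_-,V_a-\omega(a)]w+[\Pi_-,W_a]\bar w+\Pi_-\big(-\nu w+\mathsf q_a(w)+N(w)+O(\ell^3)\big).
\]
We have $f\in L^2\Hr$. We claim that also $f\in L^{4/3}\Hr_{-5}$. The commutators, $\nu w$ and $\mathsf q_a(w)-\mathsf q_a(w^\flat)$ are of type $L^2\times L^4$. The cubic terms are $O(\ell^3)$ in $\Hr_{-5}$. If $a$ were constant, $\Pi_-\mathsf q_a(w^\flat)$ would vanish, since $\Sigma+\Sigma$ does not meet $\supp\Pi_-$. So this term is a commutator, of type $L^2\times L^2$, and it lies in $L^1\cap L^\infty$. This proves the claim.

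By \eqref{e:wminus}, $\la w_-,f\ra$ is integrable. Hence
\[
2\Im\la w_-,W_a\bar w_+\ra\sim\partial_t\|w_-\|^2\sim0 .
\]
By \eqref{e:last}, $\|w(t)\|^2$ converges as $t\to\pm\infty$. As $a\mapsto\|Q_a\|^2$ is strictly increasing, so does $a(t)$. This proves (3) and Theorem \ref{t:true}. \qed

\appendix
\section{Local estimates}\label{s:local}
We begin with the stationary system \eqref{e:ode}, for real $E$. Put $r_E:=8/\max(|E|,16)$. If $|E|>16$ and $r\ge r_E$, then $|v^*Mv|\simeq|E||v|^2$, and \eqref{e:id} with $f=0$ shows that the transfer matrices are bounded. If $|E|\le16$, they are obviously bounded over unit intervals of $[r_E,\infty)$. So, uniformly in $E$ and $k\ge0$,
\begin{equation}\label{e:A1}
\sup_{\max(k,r_E)\le r\le k+1}|v(r)|\lesssim\|v\|_{L^2(k,k+1)}+\|f\|_{L^1(k,k+1)} .
\end{equation}
On $(0,r_E)$ we use the variable $r/r_E$. The system is then an Euler system with exponents $\pm s$, perturbed by a bounded constant matrix. As $1<2s<2$, the Frobenius method gives two solutions which are $O((r/r_E)^{\pm s})$ and have Wronskian $1$, uniformly in $E$. Let $K(r,r'):=\min(r/r',r'/r)^s$. By variation of constants, a bounded solution of \eqref{e:ode} is a multiple of $\varphi(E,\cdot)$ plus $O(\int_0^{r_E}K|f|\,dr')$. Hence
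\begin{equation}\label{e:A2}
|v(r)|\lesssim(r/r_E)^s|v(r_E)|+\int_0^{r_E}K(r,r')|f(r')|\,dr',\qquad r\le r_E .
\end{equation}
In particular, \eqref{e:A1} holds with the supremum over the whole interval $(k,k+1)$.

\proof[Proof of Lemma \ref{l:local}]
We multiply $v$ by a cut-off which equals $1$ on $(t-1,t+1)$ and is supported in $(t-2,t+2)$. The commutator is a source which is controlled by the right-hand side of the lemma. So we may assume that $v$ and $f$ are supported in this interval. Put
\[
\mathsf a(E):=\|\hat v(E)\|_{L^2(k,k+1)}+\|\hat f(E)\|_{L^1(k,k+1)} .
\]
By Minkowski's inequality, $\|\la E\ra\mathsf a\|_{L^2}$ is controlled by the right-hand side as well. Since $|\hat v(E,r)|\lesssim\mathsf a(E)$, this bounds $\sup_r[v]$ and settles the case $k\ge1$.

Let $k=0$. The Euler operator $h-\beta$ has a right inverse $\mathcal G$ on $(0,1)$ whose kernel is $O(K)$. As $s>1/2$, the Schur test and the Cauchy--Schwarz inequality give
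\[
\|r^{-1}\sup_t|\mathcal Gf|\|_{L^2}+\sup_{t,r}r^{-1/2}|\mathcal Gf|\lesssim\|\sup_t|f|\|_{L^2(0,1)} .
\]
The function $\tilde v:=v+\mathcal Gf$ satisfies $(h-E)\hat{\tilde v}=(\beta-E)\mathcal G\hat f=O(\la E\ra\mathsf a)$. By \eqref{e:A2} and $s<1$,
\[
\sup_t|\tilde v(t,r)|\lesssim\int\min(1,\la E\ra r)^s\,\mathsf a(E)\,dE .
\]
Let $\mathsf a_l$ be the $L^2$ norm of $\la E\ra\mathsf a$ over $\la E\ra\simeq2^l$. For $r\simeq2^{-j}$ we obtain
\[
r^{-1/2}\sup_t|\tilde v|\lesssim\sum_l2^{(j-l)/2}\min(1,2^{(l-j)s})\,\mathsf a_l .
\]
This is a convolution with a summable sequence, again because $s>1/2$. It is therefore bounded in $\ell^2_j$, which controls the two remaining terms of $x_0$. \qed

\proof[Proof of Lemma \ref{l:lwp}]
Let $f\in Y^1_0$ have compact support in time, and let $(D_t-h)v=f$ with $v(0)\in\Hr^1$. Suppose first that $f$ is smooth in $t$. The conservation of the norm under $e^{-ith}$, applied to $v$ and $\partial_tv$, gives with \eqref{e:pair}
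\[
\|v\|^2_{W^{1,\infty}(\R;\Hr)}\lesssim\|v(0)\|_{\Hr^1}^2+\|f\|_{Y^1_0}^2+\|f\|_{Y^1_0}\|v\|_{X^\infty_0}.
\]
With Lemma \ref{l:local} and the equation, we infer
\[
\|v\|_{X^\infty_0}+\|v\|_{L^\infty\Hr^1}\lesssim\|v(0)\|_{\Hr^1}+\|f\|_{Y^1_0}.
\]
By mollification in time, this holds for general $f$, and $v\in C\Hr^1\cap C^1\Hr$. The restriction of $v$ to an interval containing $0$ depends only on $v(0)$ and on the restriction of $f$. By \eqref{e:tri}, $N$ is a bounded cubic map from $X^\infty_0$ to $Y^\infty_0$. The contraction principle in the restriction spaces concludes. \qed

\section{The Fermi golden rule}\label{s:FGR}
\begin{proposition}\label{p:generic}
Condition \eqref{e:FGR} holds for all $Z\in(0,\sqrt3/2)$ outside a countable set.
\end{proposition}

\proof
Fix $2\le n\le\infty$. Up to a non-zero factor, $\Gamma_n(\lambda_n)$ equals
\[
\gamma_n(Z):=\int_0^\infty r^{-2}\big(\varphi(e_1,r)^T\beta\varphi(e_n,r)\big)\big(\varphi(\lambda_n,r)^T\beta\varphi(e_n,r)\big)\,dr .
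\]
The integrand makes sense for all $0<Z<1$, and $\lambda_n>1$ on this whole range. We continue $\gamma_n$ to a complex neighborhood of $(0,1)$.

The Frobenius recursion for $r^{-s}\varphi(E,r)$ has denominators $j(j+2s)$, with $j\ge1$. So this function is holomorphic in $(Z,E,r)$ for $Z$ near $(0,1)$. For finite $l$, the form of $\varphi(e_l,\cdot)$ as $r^s$ times an exponential times a polynomial persists by analytic continuation. In particular, $\varphi(e_1,r)=r^se^{-Zr}\xi$. For real $E\ge1$, the eigenvalues of $\Jc(E-\beta)$ are purely imaginary. Hence, given $\iota>0$, Gronwall's lemma yields $\varphi(E,r)=O(e^{\iota r})$ for $r\ge1$, uniformly in a complex neighborhood of any such real pair $(Z,E)$. The integral over $(1,\infty)$ is therefore holomorphic near $(0,1)$.

On $(0,1)$, the integrand is $r^{4s-2}\big((\xi^T\beta\xi)^2+O(r)\big)$, and $\xi^T\beta\xi=2s/(1+s)$. Consequently,
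\[
\gamma_n(Z)=\frac{4s^2}{(1+s)^2(4s-1)}+\text{a function holomorphic near }(0,1).
\]
This meromorphic function has a pole at $s=1/4$, that is, at $Z=\sqrt{15}/4$. So it does not vanish identically, and its zeros are isolated. The union over $n$ of these sets of zeros is countable. \qed

\begin{thebibliography}{99}
\bibitem{B1} N. Boussaid, \emph{Stable directions for small nonlinear Dirac standing waves}, Comm. Math. Phys. 268 (2006).
\bibitem{B2} N. Boussaid, \emph{On the asymptotic stability of small nonlinear Dirac standing waves in a resonant case}, SIAM J. Math. Anal. 40 (2008).
\bibitem{BCo} N. Boussaid and A. Comech, \emph{Nonlinear Dirac equation: spectral stability of solitary waves}, Amer. Math. Soc., 2019.
\bibitem{BC} N. Boussaid and S. Cuccagna, \emph{On stability of standing waves of nonlinear Dirac equations}, Comm. Partial Differential Equations 37 (2012).
\bibitem{BG} N. Boussaid and S. Gol\'enia, \emph{Limiting absorption principle for some long range perturbations of Dirac systems at threshold energies}, Comm. Math. Phys. 299 (2010); arXiv:0906.1495.
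\bibitem{BP} V. Buslaev and G. Perelman, \emph{On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).
\bibitem{CDS} F. Cacciafesta, E. Danesi and \'E. S\'er\'e, \emph{Generalized Strichartz estimates for the massive Dirac equation with critical potentials}, arXiv:2510.23283.
\bibitem{CPS} A. Comech, T. V. Phan and A. Stefanov, \emph{Asymptotic stability of solitary waves in generalized Gross--Neveu model}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).
\bibitem{CM} S. Cuccagna and M. Maeda, \emph{A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II}, Discrete Contin. Dyn. Syst. Ser. S 14 (2021).
\bibitem{CT} S. Cuccagna and M. Tarulli, \emph{On stabilization of small solutions in the nonlinear Dirac equation with a trapping potential}, J. Math. Anal. Appl. 436 (2016).
\bibitem{FS} S. Fournais and E. Skibsted, \emph{Zero energy asymptotics of the resolvent for a class of slowly decaying potentials}, Math. Z. 248 (2004).
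\bibitem{GJZ} X. Gao, Q. Jia and J. Zhang, \emph{Sharp dispersive estimates for the Schr\"odinger equation with an attractive Coulomb potential}, arXiv:2609.13639.
\bibitem{Kato} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).
\bibitem{KK} A. I. Komech and A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017).
\bibitem{PS} D. Pelinovsky and A. Stefanov, \emph{Asymptotic stability of small gap solitons in nonlinear Dirac equations}, J. Math. Phys. 53 (2012).
\bibitem{Sigal} I. M. Sigal, \emph{Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
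\bibitem{SW1} A. Soffer and M. I. Weinstein, \emph{Multichannel nonlinear scattering for nonintegrable equations}, Comm. Math. Phys. 133 (1990).
\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).
\bibitem{Soler} M. Soler, \emph{Classical, stable, nonlinear spinor field with positive rest energy}, Phys. Rev. D 1 (1970).
\bibitem{Thaller} B. Thaller, \emph{The Dirac equation}, Springer, 1992.
\bibitem{VGT} B. L. Voronov, D. M. Gitman and I. V. Tyutin, \emph{The Dirac Hamiltonian with a superstrong Coulomb field}, Theoret. and Math. Phys. 150 (2007).
\bibitem{Weidmann} J. Weidmann, \emph{Spectral theory of ordinary differential operators}, Lecture Notes in Math. 1258, Springer, 1987.
\end{thebibliography}
\end{document}
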